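\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathptmx}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\paragraph#1{\subsubsection*{{\bf #1}}}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\Heis}{\mathsf H^g}\newcommand{\M}{\mathsf M}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hgt}{\operatorname{Hgt}}\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ov}{\operatorname{ov}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sa}{\mathsf a}\newcommand{\su}{\mathsf u}\newcommand{\sm}{\mathsf m}
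\newcommand{\bn}{\mathbf n}\newcommand{\bm}{\mathbf m}\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}\newcommand{\cM}{\mathcal M}\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Sharp equidistribution on Heisenberg nilmanifolds]{Sharp equidistribution over Lipschitz regions for Abelian actions on Heisenberg nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the almost sure growth of the Birkhoff integrals of $d$-dimensional isotropic subgroups on the Heisenberg nilmanifold of dimension $2g+1$, taken over the dilates of an arbitrary region with Lipschitz boundary. They are $o(T^{d/2}\psi(\log T))$ if and only if $\int^\infty\psi^{-(2g+2)}$ converges, and the upper bound holds in the optimal range of Sobolev orders. We prove the same dichotomy for finite theta sums in $g$ variables over any such region, with the upper bound uniform in the linear term and the lower bound valid when there is none. Upper bounds of this strength were known for rectangular boxes and smooth weights. The main tool is a count of the solutions of the quadratic Parsell--Vinogradov system on thin sets.
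\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

As soon as $d>1$, the speed at which the averages of an $\R^d$-action converge depends on the shape of the sets over which one averages. For Abelian actions on Heisenberg nilmanifolds, the renormalization method of \cite{FF,CF} is very effective on cubes, because each face of a cube is a cube in an orbit of a subgroup. A curved boundary has no such structure. In this article we find the exact almost sure rate for the following class of regions.

\begin{definition}
A \emph{Lipschitz region} is a bounded Borel set $\Omega\subset\R^d$ with non-empty interior whose boundary is contained in a finite union of graphs of Lipschitz functions over hyperplanes. (For $d=1$ the boundary is a finite set.)
\end{definition}

Polytopes, convex bodies and bounded domains with $C^1$ or Lipschitz boundary are examples. Throughout, $g\ge2$, $e(t)=\exp(2\pi it)$, and $\psi\colon[0,\infty)\to(0,\infty)$ is non-decreasing. Our results depend on whether or not
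\begin{equation}\label{eq:psi}
\int_0^\infty\psi(t)^{-(2g+2)}\,dt<\infty .
\end{equation}

\paragraph{Birkhoff integrals of isotropic subgroups}
Let $\M$ be the standard Heisenberg nilmanifold of dimension $2g+1$, and let $(X_i,\Xi_j,Z)$ be the standard basis of its Lie algebra (see Section~\ref{sec:theta}). Let $C_0^\infty(\M)$ be the space of smooth functions with zero mean on each orbit of the center, and let $\|\cdot\|_s$ be the $L^2$ Sobolev norm of order $s$. For $1\le d\le g$ and $\alpha\in\Sp_{2g}(\R)$ put
\[
X_i^\alpha=\alpha^{-1}X_i,\qquad \mathsf P^{\alpha}_x=\exp(x_1X_1^\alpha+\dots+x_dX_d^\alpha)\quad(x\in\R^d).
\]
We call $f$ a \emph{coboundary} if $f=\sum_{i\le d}X_i^\alpha f_i$ with $f_i\in C_0^\infty(\M)$.

\begin{theorem}\label{thm:A}
Let $1\le d\le g$, let $\Omega\subset\R^d$ be a Lipschitz region, and let $s>g+(1-d)/2$.
\begin{enumerate}
\item If \eqref{eq:psi} holds, then for almost every $\alpha$, as $T\to\infty$,
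\[
\sup_{m\in\M}\ \sup_{f\in C_0^\infty(\M),\ \|f\|_s\le1}\Big|\int_{T\Omega}f(\mathsf P^\alpha_xm)\,dx\Big|=o\big(T^{d/2}\psi(\log T)\big).
\]
\item If \eqref{eq:psi} fails, then for almost every $\alpha$ and every $f\in C_0^\infty(\M)$ which is not a coboundary,
\[
\limsup_{T\to\infty}\ \frac1{T^{d/2}\psi(\log T)}\sup_{m\in\M}\Big|\int_{T\Omega}f(\mathsf P^\alpha_xm)\,dx\Big|=\infty .
\]
\end{enumerate}
\end{theorem}

For the cube, Cosentino and Flaminio \cite{CF} proved the almost sure bound $T^{d/2}(\log T)^{d+1/(2g+2)+\eps}$ when $s>d(d+11)/4+g+1/2$. For $d=1$ they obtained it without the term $d$ in the exponent of the logarithm. They suggested that their estimates should persist for regions with smooth boundary. Theorem~\ref{thm:A} confirms this for almost every $\alpha$, with the exponent $1/(2g+2)+\eps$, and shows that $\eps$ cannot be dropped. Limit theorems for these actions on rectangles are due to Kim \cite{Kim}.

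The range of $s$ is optimal as well. The number $g+(1-d)/2$ is half the codimension of an orbit. At or below this order the trace theorem fails, and the supremum in (1) is infinite for every $T$.

\paragraph{Finite theta sums}
For a real symmetric $g\times g$ matrix $Q$, a vector $\ell\in\R^g$ and a positive integer $T$, write $Q[n]=n^\top Qn$ and
\[
S_\Omega(Q,\ell;T)=\sum_{n\in\Z^g\cap T\Omega}e\big(Q[n]+\ell\cdot n\big).
\]

\begin{theorem}\label{thm:B}
Let $\Omega\subset\R^g$ be a Lipschitz region, and let $T\to\infty$ through the integers.
\begin{enumerate}
\item If \eqref{eq:psi} holds, then for almost every $Q$
\[
\sup_{\ell\in\R^g}|S_\Omega(Q,\ell;T)|=o\big(T^{g/2}\psi(\log T)\big).
\]
\item If \eqref{eq:psi} fails, then for almost every $Q$
\[
\limsup_{T\to\infty}\frac{|S_\Omega(Q,0;T)|}{T^{g/2}\psi(\log T)}=\infty .
\]
\end{enumerate}
\end{theorem}

In one variable this is the theorem of Fiedler, Jurkat and K\"orner \cite{FJK}. In several variables, Marklof and Welsh \cite{MW1} improved on \cite{CF} by proving the upper bound for Schwartz weights and for rectangular boxes, and they left the lower bound open. For those weights they also allow real dilations and translations, and in \cite{MW2} they obtain a better bound for almost every $\ell$. We do not pursue these two variants. Griffin, Marklof and Osman \cite{GMO} recently proved a limit law for $T^{-g/2}|S_\Omega(Q,0;T)|$, and tail asymptotics in the case of Schwartz weights. To our knowledge, part (2) is new even for the cube, and part (1) is new even for a ball.

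\begin{remark}
The exceptional set has to depend on $\Omega$. Take $Q=\sqrt2\,I$. Its renormalization orbit is bounded, so it satisfies the Roth condition of \cite{CF}. The sums over the open and the closed ball of radius $T$ differ, for $\ell=0$, by the number of representations of $T^2$ as a sum of $g$ squares, up to a phase. For $g\ge5$ this number is $\gg T^{g-2}\ge T^{(g+1)/2}$. So the bounds that \cite{CF} derive from that condition do not extend to theta sums over balls.
\end{remark}

Let us describe the method. We cut the indicator of $\Omega$ into smooth layers of width $\delta$ along the boundary. The normalized sum over a layer has mean square $O(\delta)$. Taking the supremum over $\ell$ and over a dyadic range of $T$ amounts to about $\delta^{-(g+1)}$ trials. Square-root cancellation in $L^{2g+2}$ is therefore exactly borderline, and we need a higher moment. We obtain the moment of order $2g+4$ on thin sets from Siegel's formula for quadratic forms. The tuples lying in a hyperplane are treated separately, in the spirit of Bourgain and Guth \cite{BG}.

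Siegel's formula was applied to the Parsell--Vinogradov system on two-dimensional boxes by Bourgain and Demeter \cite{BD}, and the sharp count on cubes is due to Guo and Zhang \cite{GZ}. What is new here is Proposition~\ref{prop:count}(b), in which one coordinate of the points may depend arbitrarily on the others.

\paragraph{Article organization}
Section~\ref{sec:theta} collects what we need about theta functions and the Siegel modular variety. Section~\ref{sec:count} contains the arithmetic. Section~\ref{sec:layers} proves a maximal inequality for boundary layers, and Section~\ref{sec:equi} proves the two theorems.

We put $q=2g+2$. The letters $c$ and $C$ denote small and large positive constants, and $\eps>0$ is arbitrary. Implied constants may depend on $g$, $\Omega$ and $\eps$.

\section{Heisenberg group and theta functions}\label{sec:theta}

\subsection{The Schr\"odinger and Weil representations}
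The group $\Heis$ is $\R^{2g}\times\R$ with the product $(z,t)(z',t')=(z+z',t+t'+\frac12\omega(z,z'))$, where $\omega((x,\xi),(x',\xi'))=\xi\cdot x'-\xi'\cdot x$. We set $\M=\Heis/(\Z^{2g}\times\frac12\Z)$. The group $G=\Sp_{2g}(\R)$ acts on $\Heis$ by automorphisms, and $\Gamma=\Sp_{2g}(\Z)$ acts on $\M$. Let $K=G\cap\mathrm O(2g)$, with Haar probability $d\kappa$.

The operators
\[
W(x,\xi)F(y)=e(\xi\cdot y-\tfrac12\xi\cdot x)F(y-x)
\]
satisfy $W(z)W(z')=e(\frac12\omega(z,z'))W(z+z')$. For $\beta\in G$ there is a unitary operator $R(\beta)$, unique up to a phase, with $R(\beta)W(z)=W(\beta z)R(\beta)$. It preserves the Schwartz space $\cS$; see \cite{Fol}. For
\[
\su_Q=\begin{pmatrix}I&0\\2Q&I\end{pmatrix},\qquad \sm_B=\begin{pmatrix}B^{-1}&0\\0&B^\top\end{pmatrix}
\]
we have $R(\su_Q)F(y)=e(Q[y])F(y)$ and $R(\sm_B)F(y)=|\det B|^{1/2}F(By)$. The renormalization flow is $\sa_{d,T}=\sm_B$ with $B=\diag(T^{-1}I_d,I_{g-d})$, and we write $\sa_T=\sa_{g,T}$.

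If $\kappa\in K$ has upper blocks $(A_1,A_2)$ with $A_2$ invertible, then $S=A_2^{-1}A_1$ is symmetric, $|\det A_2|=\det(I+S^2)^{-1/2}$, and
\begin{equation}\label{eq:kernel}
|R(\kappa)F(y)|=|\det A_2|^{-1/2}\Big|\int F(w)\,e\big(\tfrac12S[w]-w\cdot A_2^{-1}y\big)\,dw\Big|.
\end{equation}
The image of $d\kappa$ under $\kappa\mapsto S$ is a multiple of $\det(I+S^2)^{-(g+1)/2}dS$. The next lemma is a Strichartz inequality, which we prove by the Cauchy--Schwarz argument of \cite{Fos}.

\begin{lemma}\label{lem:strichartz}
We have $\int_K\|R(\kappa)F\|_{q+2}^{q+2}\,d\kappa\ll\|F\|_2^{q+2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:kernel} the left side is a multiple of
\[
\iint\Big|\int F(w)e(\tfrac12S[w]+\xi\cdot w)\,dw\Big|^{2(g+2)}d\xi\,dS .
\]
By Plancherel's theorem and the Cauchy--Schwarz inequality, it suffices that the image of Lebesgue measure on $(\R^g)^{g+2}$ under $(w_i)\mapsto(\sum w_i,\sum w_iw_i^\top)$ has bounded density. An orthogonal change of variables splits off $\sum w_i$ and leaves $\sum w_iw_i^\top$ with $g+1$ terms. The image of Lebesgue measure under this last map is the Wishart measure with $g+1$ degrees of freedom, whose density is constant on the positive cone.
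\end{proof}

\subsection{Theta functions and the height function}
For $F\in\cS$ let $\theta(F)=\sum_{n\in\Z^g}F(n)$, and put
\[
\Theta_F(\beta,z)=|\theta(R(\beta)W(z)F)|,\qquad\Theta_F^*(\beta)=\sup_z\Theta_F(\beta,z).
\]
The function $\Theta_F(\beta,\cdot)$ is periodic under the unimodular lattice $\Lambda_\beta=\beta^{-1}\Z^{2g}$. By the transformation law \cite[Theorem 4.1]{MW1}, $\Theta_F^*$ is left $\Gamma$-invariant, and $\Theta_F(\cdot,0)$ is left invariant under the theta group $\Gamma_\theta$. This group has finite index in $\Gamma$ and contains $\su_Q$ and $\sm_B$ for $Q\in\Sym_g(\Z)$ and $B\in\GL_g(\Z)$. We work on $X=\Gamma_\theta\backslash G$, with its Haar probability $\mu$.

As $z$ runs over $\R^{2g}/\Lambda_{\su_Q\sa_T}$ with Lebesgue measure, we have
\begin{equation}\label{eq:slice}
\Theta_F(\su_Q\sa_T,z)=T^{-g/2}\Big|\sum_nF\Big(\frac{n-x}T\Big)e(Q[n]+\ell\cdot n)\Big|,
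\end{equation}
where $(x,\ell)$ runs over $[0,1)^{2g}$ with Lebesgue measure. The point $z=0$ corresponds to $x=\ell=0$.

Every element of $G$ has the form $\su_S\sm_B\kappa$ with $\kappa\in K$. The \emph{height} $\Hgt(\beta)$ is the maximum of $(\det B)^2$ over the coset $\Gamma\beta$. We write $\Hgt_\theta(\beta)$ for the maximum over $\Gamma_\theta\beta$. By reduction theory (see \cite[Sections 2 and 3]{MW1}), $\Hgt(\beta)$ is attained at a \emph{reduced} element. For such an element $S$ is bounded, and $B=\diag(v_i^{1/2})U$ with $U$ bounded, triangular and unipotent and $v_1\gg\dots\gg v_g\gg1$. In these coordinates Haar measure is
\[
dS\,dU\,d\kappa\,\prod_iv_i^{-(g+1-i)}\,dv_i/v_i .
\]
Let $\mathcal O_\rho$ be the ball of radius $\rho\le1$ about the identity of $G$. The estimates below are essentially those of \cite{CF,MW1}.

\begin{lemma}\label{lem:height}
There is a continuous norm $\|\cdot\|_\cS$ on $\cS$ such that the following hold for reduced $\beta=\su_S\sm_B\kappa$.
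\begin{enumerate}
\item We have
\[
\|R(\kappa)F\|_\infty\le\Hgt(\beta)^{-1/4}\,\Theta_F^*(\beta)\le\|R(\kappa)F\|_\infty+v_g^{-1/2}\|F\|_\cS\ll\|F\|_\cS .
\]
\item For any $\beta\in G$, replacing $\beta$ by a point of $\beta\mathcal O_\rho$ changes $\log\Hgt$ and $\log\Hgt_\theta$ by $O(\rho)$. It changes $\Theta_F^*$ and $\Theta_F(\cdot,0)$ by $O(\rho\|F\|_\cS\Hgt(\beta)^{1/4})$.
\item A ball of bounded radius contains $O(\Hgt(\beta)^{1/2})$ points of $\Lambda_\beta$.
\item For $H,V\ge1$, both $\mu(\Hgt\ge H)$ and $\mu(\Hgt_\theta\ge H)$ are $\asymp H^{-q/4}$, and
\[
\mu(\Hgt\ge H,\ v_g\le V)\ll V^gH^{-(q+1)/4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Up to a phase, $\theta(W(x,\xi)R(\beta)F)$ is a Fourier series in $\xi$ whose coefficients have moduli $|\det B|^{1/2}|R(\kappa)F(B(n-x))|$. Its supremum lies between the largest coefficient and the sum of all of them. We have $R(\kappa)F(y)\ll(1+|y|)^{-g-1}$ uniformly in $\kappa$, and $|Bn|\gg v_g^{1/2}|n|$. So all the terms but one together contribute $O(v_g^{-1/2})$.

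(2) The claim on heights is immediate from the Iwasawa decomposition. For the rest, use $\Theta_F(\beta b,z)=\Theta_{R(b)F}(\beta,bz)$ and apply (1) to $R(b)F-F$, strengthening the norm if necessary.

(3) The lattice $\kappa\Lambda_\beta$ consists of the points $(Bn,B^{-\top}(n'-2Sn))$ with $n,n'\in\Z^g$. There are $O(1)$ choices of $n$ and then $O(\prod v_i^{1/2})$ choices of $n'$.

(4) Put $t_j=v_j/v_{j+1}$ for $j<g$, and $t_g=v_g$. Then $\Hgt=\prod t_j^j$, and the density is $\prod(t_j^j)^{-(2g+1-j)/2}dt_j/t_j$ on $t_j\gg1$. The exponent $(2g+1-j)/2$ equals $q/4$ for $j=g$ and is at least $(q+2)/4$ for $j<g$. Integration gives the upper bounds. The lower bounds follow because a Siegel set maps to $X$ with bounded multiplicity.
\end{proof}

\subsection{Expanding horospheres and shrinking targets}
We use two results of Kleinbock and Margulis. Let $\mu_N$ be the image on $X$ of the Haar probability of $\Sym_g(\R)/\Sym_g(\Z)$ under $Q\mapsto\su_Q\sa_N$. Exponential mixing and thickening \cite[Section 2.4]{KM1} give $c_0>0$ and $l_0$ such that $|\mu_N(\phi)-\mu(\phi)|\ll N^{-c_0}\|\phi\|_{C^{l_0}}$ for all $\phi$ with bounded derivatives. Smoothing an indicator function at scale $\rho$, we get, for every Borel set $E\subset X$,
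\begin{equation}\label{eq:transfer}
\begin{split}
\mu_N(E)&\le\mu(E\mathcal O_\rho)+O(\rho^{-l_0}N^{-c_0}),\\
\mu(E)&\le\mu_N(E\mathcal O_\rho)+O(\rho^{-l_0}N^{-c_0}).
\end{split}
\end{equation}

By Lemma~\ref{lem:height}, $\log\Hgt_\theta$ is uniformly continuous and has an exact exponential tail. It is therefore distance-like in the sense of \cite{KM2}, and the Borel--Cantelli theorem \cite[Theorems 1.7 and 4.3]{KM2} gives the following.

\begin{proposition}\label{prop:KM}
Let $1\le d\le g$, and let $\lambda_n\ge1$ satisfy $\sum\lambda_n^{-q}=\infty$. Then for almost every $\beta$
\[
\liminf_{M\to\infty}\frac{\#\{n\le M:\Hgt_\theta(\beta\sa_{d,2^n})\ge\lambda_n^4\}}{\sum_{n\le M}\lambda_n^{-q}}>0 .
\]
\end{proposition}

For $d=g$ the conclusion also holds at $\beta=\su_Q$ for almost every $Q$. Indeed, the products $\su_Qb$, with $b$ block upper triangular and near the identity, fill an open set, and $\sa_T^{-1}b\sa_T$ stays bounded for $T\ge1$. It remains to apply the proposition to $(C\lambda_n)$ and use Fubini's theorem.

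\section{Quadratic Diophantine systems on thin sets}\label{sec:count}

\subsection{Representations of quadratic forms}
In this subsection, lattices are integral and positive definite. Let $L$ have rank $m$ and determinant $D$. Let $e_1,\dots,e_m$ be the elementary divisors of its Gram matrix, ordered so that $e_{i+1}\mid e_i$. The integral overlattices $M\supset L$ of rank $m$ correspond to the isotropic subgroups of $L^*/L$. We put
\[
\ov(L)=\sum_M1,\qquad\ov_1(L)=\sum_M[M:L]^{-1}.
\]
Fix a lattice $E$ of rank $k+1$, and let $r_E(L)$ be the number of isometric embeddings $L\to E$. We need three classical estimates.

First, for $m=k$ or $m=k-1$, Siegel's formula \cite{Sie,Kit} bounds the number of \emph{primitive} embeddings by $O(D^{(k-m)/2+\eps})$. Indeed, the primitive local densities are uniformly bounded, and their product over the primes not dividing $2D\det E$ is $O(D^\eps)$. Every embedding of $L$ extends to a primitive embedding of an overlattice, so
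\begin{equation}\label{eq:siegel}
r_E(L)\ll D^\eps\ov(L)\quad(m=k),\qquad r_E(L)\ll D^{1/2+\eps}\ov_1(L)\quad(m=k-1).
\end{equation}

Second, there are $O(D^\eps)$ genera with given elementary divisors. By the mass formula \cite{CS}, each has mass $O(D^\eps\prod_{i<j}(e_i/e_j)^{1/2})$. So the number of isometry classes with these divisors is
\begin{equation}\label{eq:mass}
\ll D^{(m+1)/2+\eps}\prod_ie_i^{-i}.
\end{equation}

Third, for a prime $p$, list the non-zero numbers $l_t=\#\{i:p^t\mid e_i\}$, $t\ge1$. By Birkhoff's formula \cite{Bir}, the $p$-part of $L^*/L$ has $O(p^{\sum j_t(l_t-j_t)})$ subgroups with corresponding invariants $(j_t)$. Such a subgroup has order $p^{\sum j_t}$. Hence
\begin{equation}\label{eq:birkhoff}
\ov(L)\ll D^\eps\prod_pp^{\sum_t\lfloor l_t^2/4\rfloor},\qquad
\ov_1(L)^2\ll D^\eps\prod_pp^{\sum_t(l_t-1)^2/2}\le D^\eps\prod_ie_i^{i-1}.
\end{equation}
If $p$ is odd and the $p$-part is $(\Z/p)^2$, it has at most three isotropic subgroups. In that case the factor $p$ may be omitted from the first product.

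The next lemma bounds $\ov(L)$ in terms of a sublattice of corank one alone. We write $\rad D$ for the product of the primes dividing $D$.

\begin{lemma}\label{lem:corank}
Let $L=L'\oplus\Z x$ (not necessarily an orthogonal sum), with $\det L=D$ and $\det L'=D'$. Then
\[
\ov(L)\ll(DD')^\eps\,\ov_1(L')\,D'/\rad D' .
\]
\end{lemma}

\begin{proof}
Let $M\supset L$ be integral, and put $M'=M\cap\Q L'$. Then $M=M'\oplus\Z y$ with $x\in ty+M'$ for a positive integer $t$ with $t^2\mid D$. Fix $M'$ and $t$. The component of $y$ orthogonal to $L'$ is then determined. The other component $y_1$ lies in $M'^*$, and $M$ depends only on its class in $M'^*/M'$. Since $|y|^2\in\Z$, the value of $|y_1|^2$ modulo $1$ is prescribed.

For an odd prime $p\mid\det M'$, the $p$-part of $M'^*/M'$ has a cyclic orthogonal summand of order $p^a$ with $a\ge1$. A congruence $uw^2\equiv b\pmod{p^a}$ with $p\nmid u$ has at most $2p^{a-1}$ solutions. So there are $O(D'^\eps\det M'/\rad\det M')$ choices for $y_1$. With $h=[M':L']$ we have $\det M'=D'/h^2$ and $\rad D'\le h\rad\det M'$. Summing over $M'$ and $t$ gives the lemma.
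\end{proof}

\subsection{The Parsell--Vinogradov system}
For tuples $\bn=(n_1,\dots,n_s)$ and $\bm=(m_1,\dots,m_s)$ of points of $\Z^k$, write $\bn\sim\bm$ if
\[
\sum n_i=\sum m_i,\qquad\sum n_in_i^\top=\sum m_im_i^\top .
\]
Let $r(\bn)$ be the number of $\bm\sim\bn$. The \emph{rank} of $\bn$ is the dimension of its affine span. Equivalent tuples have the same rank, and their largest entries are comparable. We view $\bn$ as a $k\times s$ matrix and write $\bn=(\bn',v)$, where $v$ is the last row.

\begin{proposition}\label{prop:count}
Let $k\ge1$ and $s=k+2$, and let all entries of $\bn$ be at most $N$ in absolute value. There is $c>0$ such that:
\begin{enumerate}
\item[(a)] $\displaystyle\sum_{\operatorname{rank}\bn=k}r(\bn)^{1+c}\ll N^{k(k+2)+\eps}$;
\item[(b)] for $k\ge2$, $\displaystyle\sum_{\bn'}\ \max_{v:\ \operatorname{rank}(\bn',v)=k}r(\bn',v)\ll N^{(k-1)(k+2)+\eps}$;
\item[(c)] for $0\le j\le k$, $\displaystyle\sum_{\operatorname{rank}\bn=k-j}r(\bn)\ll N^{k(k+2)-j+\eps}$.
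\end{enumerate}
\end{proposition}

\begin{proof}
Let $\one=(1,\dots,1)$ and $E=\Z^s\cap\one^\perp$. Map each row $x$ to $sx-(x\cdot\one)\one\in E$. On rows of size $O(N)$ this map is $O(N)$-to-one. If $\bn$ has rank $k$, the images of its rows form a basis of a lattice $L$, and $r(\bn)\le r_E(L)$.

Consider $m$ rows with independent images. These images generate a lattice $L$ with $D\ll N^{2m}$, which has $O(N^m/\sqrt D)$ vectors of length $O(N)$. So a given isometry class arises from $O(N^mr_E(L)(N^m/\sqrt D)^m)$ choices of the rows. By \eqref{eq:mass}, the sum over all such rows of a function $w(L)\ge0$ of the class is
\begin{equation}\label{eq:master}
\ll N^{m+m^2+\eps}\sum_{(e_i):\ D\ll N^{2m}}D^{1/2}\prod_ie_i^{-i}\ \max_Lr_E(L)w(L),
\end{equation}
where the maximum is over the lattices with elementary divisors $(e_i)$.

(a) Take $m=k$, $c=1/k^2$ and $w=r_E^{1+c}$. By \eqref{eq:siegel} it suffices to show that $\sum\prod e_i^{-i}\max\ov(L)^{2+c}\ll N^\eps$. Apply \eqref{eq:birkhoff}. The weight of $(l_t)$ at the prime $p$ is
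\[
\prod_tp^{(2+c)\lfloor l_t^2/4\rfloor-l_t(l_t+1)/2}.
\]
The exponent is $-1$ for $l_t=1$, at most $-3/4$ for $l_t=2$, and at most $-7/4$ for $l_t\ge3$. For the sequence consisting of the single term $2$, the remark after \eqref{eq:birkhoff} improves the weight to $p^{-3}$. So the Euler factor at $p$ is $1+O(1/p)$. The product over $p\ll N^{2k}$ is $O(N^\eps)$.

(b) Take $m=k-1$. By \eqref{eq:siegel} and Lemma~\ref{lem:corank}, the maximum over $v$ is $O(N^\eps w(L))$, where $L$ now comes from $\bn'$ and $w(L)=\ov_1(L)D/\rad D$. By \eqref{eq:siegel} and \eqref{eq:birkhoff},
\[
r_E(L)w(L)\ll N^\eps\frac{D^{3/2}}{\rad D}\prod_ie_i^{i-1}.
\]
So \eqref{eq:master} is $\ll N^{m+m^2+\eps}\sum_{D\ll N^{2m}}D/\rad D$. Rankin's trick gives $\sum_{D\le x}1/\rad D\ll x^\eps$, and the total is $O(N^{m(m+3)+\eps})$, as claimed.

(c) The case $j=0$ follows from (a). For $j\ge1$ we show that each solution of rank $k-j$ produces $N$ solutions of rank $k-j+1$ with entries $O(N)$, each of which is obtained $O(1)$ times. Induction on $j$ then finishes the proof.

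Give $\Z^{2s}$ the form $b(x,y)=|x|^2-|y|^2$. The relation $\bn\sim\bm$ says that $(\one,\one)$ and the rows of the matrix $(\bn,\bm)$ span a totally isotropic space. Let $\cL$ be the lattice of integer points of this space. It has rank $k-j+1<s$. Let $\cL'$ be its $b$-orthogonal complement in $\Z^{2s}$, which has the same covolume as $\cL$. Let $\mathcal E$ be the Euclidean orthogonal projection of $\cL'$ along $\R\cL$. Then $\mathcal E$ has covolume $1$. The form $b$ descends to an integral form on $\mathcal E$ with $|b(u)|\le|u|^2$, and this form is isotropic by Witt's theorem.

We claim that $\mathcal E$ has a non-zero isotropic vector $u$ of length $O(1)$. Any non-zero vector of length less than $1$ will do. If there is none, Minkowski's second theorem gives a basis of bounded length. Then the Gram matrix of $b$ belongs to a fixed finite set, and the claim follows again. Choose $u$ as a function of $\cL$.

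The space $\R\cL$ is spanned by vectors of $\cL$ of length $O(N)$. So for $1\le t\le N$ we may fix a lift $u_t\in\cL'$ of $tu$ of length $O(N)$, depending only on $\cL$ and $t$. Some row of $(\bn,\bm)$ is a linear combination of $(\one,\one)$ and the other rows. Adding $u_t$ to it gives a solution of rank $k-j+1$. From this solution and the index of the row we recover $\cL$, then $t$, and then the original solution.
\end{proof}

\subsection{Mean values on thin sets}
Fix a finite set of primitive vectors $u\in\Z^g$. We say that $A\subset\Z^g\cap[-N,N]^g$ has \emph{thickness} $Y\le N$ if it is a union of sets $A_u$, where $A_u$ has at most $Y$ points on each line parallel to $u$. For $a\colon\Z^g\to\mathbb C$ with $|a|\le1$, put
\[
S(Q,\ell)=N^{-g/2}\sum_na(n)e(Q[n]+\ell\cdot n).
\]
Integrals in $Q$ and $\ell$ are taken over the tori of periods. We will use the following inequality. If $P$ is a trigonometric polynomial of degree $O(N)$ in $k$ variables, and $\Phi\ge0$ is convex and non-decreasing, then
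\begin{equation}\label{eq:nikolskii}
\Phi(c\|P\|_\infty)\ll N^k\int\Phi(|P|).
\end{equation}
It follows from Jensen's inequality applied to the de la Vall\'ee Poussin kernel.

\begin{proposition}\label{prop:mean}
Let $a$ be supported in a set $A$ of thickness $Y=\delta N$.
\begin{enumerate}
\item[(a)] We have $\iint|S|^{q+2}\,dQ\,d\ell\ll N^\eps(\delta^{g+2}+N^{-1})$.
\item[(b)] Suppose that each affine hyperplane contains at most $\tau YN^{g-1}$ points of $A$. Then for every $\lambda>0$
\[
\iint_{|S|>\lambda}|S|^q\,dQ\,d\ell\ll N^\eps\delta^{g+1}\big(\tau^c+\delta+\delta\lambda^{-2}\big).
\]
\item[(c)] If instead $a$ is supported in the intersection of $[-N,N]^g$ with an affine hyperplane, then $\int\sup_\ell|S|^q\,dQ\ll N^{-2+\eps}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a) and (b), split $a$ according to the sets $A_u$ and change variables by $\GL_g(\Z)$. We may thus assume that there is only one direction, that of the last coordinate. Proposition~\ref{prop:count}(b) then gives
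\begin{equation}\label{eq:generic}
\sum_{\bn\in A^{g+2},\ \operatorname{rank}\bn=g}r(\bn)\ll Y^{g+2}N^{(g-1)(g+2)+\eps}=\delta^{g+2}N^{g(g+2)+\eps}.
\end{equation}
Orthogonality and Proposition~\ref{prop:count}(c) now give (a).

For (b), expand $S^{g+1}=P_0+P_1$. Here $P_1$ collects the $(g+1)$-tuples of rank $g$, and $P_0$ collects the others. Where $|S|>\lambda$ we have
\[
|S|^q\le2|P_0|^2+2\lambda^{-2}|P_1S|^2 .
\]
Only $(g+2)$-tuples of rank $g$ occur in $P_1S$. So \eqref{eq:generic} gives $\iint|P_1S|^2\ll N^\eps\delta^{g+2}$.

Next, $N^{g(g+1)}\iint|P_0|^2$ is at most the number of pairs $(\bn',v)\sim(\bm',v^*)$ in $A^{g+1}$ of rank less than $g$. For such a pair, $\bn'\sim\bm'$ is a solution of the system in Proposition~\ref{prop:count} with $k=g-1$. Let $g-1-j$ be its rank. Given $\bn'$, $\bm'$ and $v$, the vector $v^*$ lies on a sphere in an affine space of dimension $j+1$. Each of its coordinates takes at most $Y$ values, so there are at most $2Y^j$ choices for $v^*$. By Proposition~\ref{prop:count}(c), the terms with $j\ge1$ contribute
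\[
\ll\sum_{j\ge1}N^{g^2-1-j+\eps}Y^{g+1+j}\ll\delta\,Y^{g+1}N^{g^2-1+\eps}.
\]

The terms with $j=0$ contribute at most $2\sum r(\bn')w(\bn')$. Here $w(\bn')\le Y^{g+1}$ counts the $v$ for which $(\bn',v)$ lies in $A^{g+1}$ and has rank less than $g$. In such a tuple one point lies in the affine span of the others, so $\sum w\ll\tau Y^{g+1}N^{g^2-1}$. H\"older's inequality and Proposition~\ref{prop:count}(a) bound this contribution by $O(\tau^cY^{g+1}N^{g^2-1+\eps})$. This proves (b).

For (c), we may assume that $n_g$ is an affine function of the other coordinates on the hyperplane. Then $\sup_\ell|S|$ is attained with any prescribed value of $\ell_g$, and \eqref{eq:nikolskii} gives $\sup_\ell|S|^q\ll N^{g-1}\int|S|^q\,d\ell$. Solutions in the hyperplane project injectively to solutions in $\Z^{g-1}$. By Proposition~\ref{prop:count}(c) there are $O(N^{g^2-1+\eps})$ of those. The total exponent is $(g-1)+(g^2-1)-g(g+1)=-2$.
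\end{proof}

\section{Boundary layers and maximal estimates}\label{sec:layers}

\subsection{Layers}
Fix a compact set $\Sigma\subset\R^g$ contained in a finite union of Lipschitz graphs. A \emph{layer of width} $\delta\le1$ is a smooth function $F$ supported within distance $O(\delta)$ of $\Sigma$, with $\partial^\nu F=O_\nu(\delta^{-|\nu|})$ for all $\nu$. Estimates for layers depend only on $\Sigma$ and on these implied constants. We have $\|F\|_2^2\ll\delta$, and $\|F\|_\cS\ll\delta^{-l}$ for some fixed $l$.

The chords of a Lipschitz graph avoid an open cone of directions, and this cone contains a primitive integer vector $u$. Every line parallel to $u$ meets the $\delta$-neighborhood of the graph in a set of diameter $O(\delta)$. Hence, if $T\asymp N$ and $\delta N\ge1$, the integer points within distance $O(\delta N)$ of $T\Sigma+x$, for $x\in[0,1)^g$, form a set of thickness $O(\delta N)$ in a cube of side $O(N)$.

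\begin{lemma}\label{lem:sobolev}
Let $F$ be a layer of width $\delta$, and let $\mathcal B=\{(x,\xi)\in[0,\delta]^g\times[0,1]^g\}$. There are $O(1)$ layers $F'$ of width $\delta$ such that, for every distribution $\mathcal D$,
\[
|\mathcal D(F)|\ll\sum_{F'}\delta^{-g}\int_{\mathcal B}|\mathcal D(W(z)F')|\,dz,\qquad
|\mathcal D(F)|\ll\sum_{F'}\delta^{-1}\int_0^\delta|\mathcal D(R(\sa_{d,e^t})F')|\,dt .
\]
\end{lemma}

\begin{proof}
Apply the inequality $|w(0)|\le\eta^{-1}\int_0^\eta(|w|+\eta|w'|)$ in each variable to $w(x,\xi)=\mathcal D(W(x,0)W(0,\xi)F)$, and to $w(t)=\mathcal D(R(\sa_{d,e^t})F)$. The operators $\delta\partial_{x_i}$, $\partial_{\xi_i}$ and $\delta\partial_t$ replace $F$ by bounded linear combinations of $F$, $y_iF$, $\delta\partial_iF$ and $\delta y_i\partial_iF$. These are all layers of width $\delta$.
\end{proof}

Define the maximal function
\[
\cM_F(\beta)=\sup_{1\le T\le2}\Theta_F^*(\beta\sa_{d,T}).
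\]
Let $\Phi\ge0$ be convex and non-decreasing. Apply Lemma~\ref{lem:sobolev} to $\mathcal D=\theta\circ R(\beta\sa_{d,T})W(z)$, and then use Jensen's inequality. By Lemma~\ref{lem:height}(3), a translate of $\mathcal B$ covers $\R^{2g}/\Lambda_\beta$ at most $O(\Hgt(\beta)^{1/2})$ times. With the integrals in $z$ taken over the torus of periods, we obtain
\begin{align}
\Phi(c\,\Theta_F^*(\beta))&\ll\delta^{-g}\Hgt(\beta)^{1/2}\sum_{F'}\int\Phi(\Theta_{F'}(\beta,z))\,dz,\label{eq:sup1}\\
\Phi(c\,\cM_F(\beta))&\ll\delta^{-g-1}\Hgt(\beta)^{1/2}\sum_{F'}\int_0^2\!\!\int\Phi(\Theta_{F'}(\beta\sa_{d,e^t},z))\,dz\,dt.\label{eq:sup2}
\end{align}

\subsection{A weak type inequality}

\begin{proposition}\label{prop:weak}
For every layer $F$ of width $\delta$ and every $\lambda>0$,
\[
\mu(\Theta_F^*>\lambda)\ll\delta^{5/4}\lambda^{-q}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:height} we may assume that $\delta$ is small. Put $\sigma=2(g+1)/(g+2)\ge3/2$. We distinguish two cases, in terms of a large constant $L$ which is fixed in the first.

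\emph{Case $\lambda>\delta^{-L}$.} Put $V=\delta^{-2l-2}$. If $\Theta_F^*>\lambda$, then $\Hgt\gg(\lambda\delta^l)^4$. By Lemma~\ref{lem:height}(4), the points with $\Theta_F^*>\lambda$ and $v_g\le V$ have measure $\ll V^g(\lambda\delta^l)^{-q-1}$. This is at most $\delta^2\lambda^{-q}$ if $L$ is large.

At the remaining points, Lemma~\ref{lem:height}(1) gives $\Hgt^{1/4}(\|R(\kappa)F\|_\infty+C\delta)>\lambda$. Haar measure is a product in $\kappa$ and the other coordinates, so these points have measure
\[
\ll\lambda^{-q}\int_K(\|R(\kappa)F\|_\infty+\delta)^q\,d\kappa .
\]
Apply Lemma~\ref{lem:sobolev} to $\mathcal D(F)=R(\kappa)F(y)$. Since $|R(\kappa)W(z)F'|$ is the translate of $|R(\kappa)F'|$ by the first component of $\kappa z$, we get
\[
\|R(\kappa)F\|_\infty^{q+2}\ll\delta^{-g}\sum_{F'}\|R(\kappa)F'\|_{q+2}^{q+2}.
\]
By Lemma~\ref{lem:strichartz}, the integral of the right side over $K$ is $O(\delta^2)$. H\"older's inequality now gives the bound $O(\delta^\sigma\lambda^{-q})$.

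\emph{Case $\lambda\le\delta^{-L}$.} Put $H=\lambda^4\delta^{-4/(g+2)}$, so that $H^{-q/4}=\delta^\sigma\lambda^{-q}$. We may assume $H\ge1$, and then $\lambda\ge\delta$. The set $\{\Hgt>H\}$ has measure $O(\delta^\sigma\lambda^{-q})$, so it remains to consider
\[
E=\{\Theta_F^*>\lambda,\ \Hgt\le H\}.
\]
Take $\rho=\delta^{L_1}$ and $N=\delta^{-L_2}$, with $L_1$ large in terms of $L$, and $L_2$ large in terms of $L_1$. By Lemma~\ref{lem:height}(2), $E\mathcal O_\rho\subset\{\Theta_F^*>\lambda/2,\ \Hgt\le2H\}$. Apply \eqref{eq:sup1} with $\Phi(x)=x^{q+2}$, then \eqref{eq:slice} and Proposition~\ref{prop:mean}(a). This gives
\[
\mu_N(E\mathcal O_\rho)\ll\lambda^{-q-2}\delta^{-g}H^{1/2}N^\eps\delta^{g+2}=N^\eps\delta^\sigma\lambda^{-q}.
\]
The error term in \eqref{eq:transfer} is $O(\delta^2\lambda^{-q})$, and $N^\eps\le\delta^{-1/4}$ for small $\eps$. The proposition follows.
\end{proof}

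Write $\|\phi\|_{r,\infty}=\sup_\lambda\lambda\,\mu(|\phi|>\lambda)^{1/r}$. For $r>1$ this is equivalent to a norm.

\begin{corollary}\label{cor:max}
For every layer $F$ of width $\delta$ we have $\|\cM_F\|_{q,\infty}\ll\delta^{1/(4q)}$.
\end{corollary}

\begin{proof}
By the second inequality of Lemma~\ref{lem:sobolev}, $\cM_F(\beta)$ is bounded by a constant times the maximum of $O(1/\delta)$ averages of the functions $\Theta_{F'}^*(\beta\sa_{d,e^t})$ over intervals of length $\asymp\delta$. Since $\mu$ is invariant, each average has $\|\cdot\|_{q,\infty}^q\ll\delta^{5/4}$. A union bound concludes the proof.
\end{proof}

Let $\Omega\subset\R^d$ be a Lipschitz region. Fix a smooth, compactly supported probability density $\varphi$ on $\R^d$, and put
\[
\chi_{-1}=0,\qquad\chi_j=1_\Omega*\big(2^{jd}\varphi(2^j\,\cdot)\big)\quad(j\ge0).
\]
Fix also $\phi_0\in C_c^\infty(\R^{g-d})$ with $\|\phi_0\|_2=1$; it is omitted when $d=g$. Then
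\[
F_j=(\chi_j-\chi_{j-1})\otimes\phi_0
\]
is a layer of width $2^{-j}$ for $\Sigma=\partial\Omega\times\operatorname{supp}\phi_0$. Corollary~\ref{cor:max} gives
\begin{equation}\label{eq:sumlayers}
\Big\|\sum_{j>J}\cM_{F_j}\Big\|_{q,\infty}^q\ll2^{-J/4}\qquad(J\ge-1).
\end{equation}

\section{Equidistribution}\label{sec:equi}

\subsection{Birkhoff integrals}
The center of $\Heis$ acts on $C_0^\infty(\M)$ through the characters $e(ht)$ with $h\in2\Z\setminus\{0\}$. Complex conjugation exchanges $h$ and $-h$, so it is enough to describe one of the two eigenspaces for each even $h>0$. Put
\[
\pi_h(x,\xi,t)=e(ht)W(x,h\xi),\qquad\theta_j(\phi)=\sum_n\phi(n+j/h)\quad\big(j\in\{0,\dots,h-1\}^g\big).
\]
The $h^g$ maps sending $\phi$ to the function $u\mapsto\theta_j(\pi_h(u)^{-1}\phi)$ are isometries of $L^2(\R^g)$ into $L^2(\M)$. Their images are orthogonal and span that eigenspace. This is the Weil--Brezin decomposition \cite{Fol}.

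Let $\beta=\alpha^{-1}$ and $\mathsf b_h=\diag(h^{-1/2}I,h^{1/2}I)\in G$. We write a smooth function in the eigenspace as
\[
f=\sum_jf_j,\qquad f_j(u)=\theta_j\big(\pi_h(u)^{-1}R(\mathsf b_h\beta)\phi_j\big),\qquad\phi_j\in\cS .
\]
Composition with $\mathsf P_x^\alpha$ replaces $\phi_j(y',y'')$ by $\phi_j(y'+\sqrt h\,x,y'')$, where $y'\in\R^d$ and $y''\in\R^{g-d}$. So, for bounded $\chi$ of compact support and $T'=\sqrt h\,T$,
\begin{equation}\label{eq:birk}
\begin{split}
\sup_m\Big|\int\chi(x/T)f_j(\mathsf P_x^\alpha m)\,dx\Big|&=h^{-d/2}\,\Theta_\Psi^*(\mathsf b_h\beta),\\
\Psi(y)&=\int\chi\Big(\frac{w-y'}{T'}\Big)\phi_j(w,y'')\,dw .
\end{split}
\end{equation}

Let $\|\cdot\|_{s,\alpha}$ be the Sobolev norm defined by the Laplacian of the basis $(\alpha^{-1}X_i,\alpha^{-1}\Xi_j,Z)$. For fixed $\alpha$ it is equivalent to $\|\cdot\|_s$. This Laplacian acts on $\phi_j$ as $h\mathcal H+4\pi^2h^2$, where $\mathcal H=-\Delta+4\pi^2|y|^2$. Hence
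\begin{equation}\label{eq:sob}
\|f\|_{s,\alpha}^2\ge h^{2s-\sigma}\sum_j\|\mathcal H^{\sigma/2}\phi_j\|_2^2\qquad(0\le\sigma\le s).
\end{equation}

\paragraph{Proof of Theorem \ref{thm:A}(1)}
Choose $\sigma$ with $g-d/2<\sigma<s-1/2$. For $z\in\R^{2(g-d)}$ put $\gamma_j(w,z)=\langle\phi_j(w,\cdot),W(z)\phi_0\rangle$, so that
\[
\phi_j(w,\cdot)=\int\gamma_j(w,z)W(z)\phi_0\,dz .
\]
Moyal's identity and interpolation give $\|(1+|w|+|z|)^\sigma\gamma_j\|_2\ll\|\mathcal H^{\sigma/2}\phi_j\|_2$. There are $2g-d<2\sigma$ variables, so $\|\gamma_j\|_1\ll\|\mathcal H^{\sigma/2}\phi_j\|_2$.

Take $\chi=1_\Omega$ in \eqref{eq:birk}, and let $F_i$ be the layers of $-\Omega$. Then $\Psi$ is the sum over $i$ of superpositions, with weight $\gamma_j$, of Heisenberg translates of $T'^{d/2}R(\sa_{d,T'})F_i$. The sum converges in $\cS$. Put $\cM=\sum_{i\ge0}\cM_{F_i}$. For $N\le T\le2N$ the quantity \eqref{eq:birk} is therefore
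\[
\ll N^{d/2}h^{-d/4}\,\|\mathcal H^{\sigma/2}\phi_j\|_2\ \cM(\mathsf b_h\beta\sa_{d,N\sqrt h}).
\]

Let $\mathcal N_h(\beta)$ be the supremum of $|\int_{T\Omega}f(\mathsf P_x^\alpha m)\,dx|$ over $m$, over $N\le T\le2N$, and over $f$ in the eigenspace with $\|f\|_{s,\alpha}\le1$. Summing over $j$ with the Cauchy--Schwarz inequality and \eqref{eq:sob}, we get
\[
\mathcal N_h(\beta)\ll N^{d/2}h^{-\eta}\,\cM(\mathsf b_h\beta\sa_{d,N\sqrt h}),\qquad\eta=s-\frac\sigma2-\frac g2+\frac d4>\frac12 .
\]
The left side is $\Gamma$-invariant, because $\Gamma$ acts on $\M$ by automorphisms. The right side is invariant under the finite index subgroup $\Gamma\cap\mathsf b_h^{-1}\Gamma\mathsf b_h$. On the quotient by this subgroup, $\cM(\mathsf b_h\beta\sa_{d,N\sqrt h})$ has the same distribution as $\cM$ has on $X$, by uniqueness of the invariant probability. So \eqref{eq:sumlayers} gives $\|\mathcal N_h\|_{q,\infty}\ll N^{d/2}h^{-\eta}$, uniformly in $h$. Consequently
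\[
\Big\|\sum_h\mathcal N_h^2\Big\|_{q/2,\infty}\ll N^d .
\]

For general $f\in C_0^\infty(\M)$ the Birkhoff integral is $\ll\|f\|_{s,\alpha}(\sum_h\mathcal N_h^2)^{1/2}$. The last factor exceeds $\lambda N^{d/2}$ only on a set of measure $O(\lambda^{-q})$. Take $N=2^n$ and $\lambda=\eps\psi(n\log2)$, apply the Borel--Cantelli lemma, and let $\eps\to0$. \qed

\medskip
When \eqref{eq:psi} fails, we fix numbers $\lambda_n\ge1$ with
\begin{equation}\label{eq:lambda}
\lambda_n/\psi(n\log2)\to\infty,\qquad\sum\lambda_n^{-q}=\infty .
\end{equation}

\paragraph{Proof of Theorem \ref{thm:A}(2)}
By Proposition~\ref{prop:KM}, for almost every $\beta$ and every $h$ we have $\Hgt(\mathsf b_h\beta\sa_{d,2^n})\ge\lambda_n^4$ for infinitely many $n$. Fix such a $\beta$, and suppose that $f$ is not a coboundary. By the solution of the cohomological equation in \cite[Section 3]{CF}, $f$ or $\bar f$ has a component $f_j$, in some eigenspace $h$, for which
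\[
\phi^\flat(y'')=\int\phi_j(w,y'')\,dw
\]
does not vanish identically.

We obtain $f_j$ by averaging, against characters, the right translates of the function by the center and by the elements $(0,n/h,0)$, $n\in\Z^g$. Also, $\chi_0$ is an average of translates of $1_\Omega$. So the supremum in the theorem is at least the quantity \eqref{eq:birk} with $\chi=\chi_0$.

In \eqref{eq:birk} we then have $\Psi=T'^{d/2}R(\sa_{d,T'})\Psi_{T'}$, where $\Psi_{T'}$ converges in $\cS$ to the non-zero function $\chi_0(-y')\phi^\flat(y'')$. Since $K$ is compact, $\min_\kappa\|R(\kappa)\Psi_{T'}\|_\infty\gg1$ for large $T'$. By Lemma~\ref{lem:height}(1), the quantity \eqref{eq:birk} is
\[
\gg_{f,\alpha}T^{d/2}\Hgt(\mathsf b_h\beta\sa_{d,T'})^{1/4}.
\]
Taking $T'=2^n$ and using \eqref{eq:lambda} completes the proof. \qed

\subsection{Theta sums}
From now on $d=g$. The matrices $\su_Q$ form a null set in $G$, and a lattice sum is sensitive to the boundary at every scale. So Theorem~\ref{thm:B} needs a separate argument. For a weight $F$, put
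\[
S_F(Q,\ell;T)=\sum_nF(n/T)e(Q[n]+\ell\cdot n).
\]

\begin{proposition}\label{prop:slice}
There is $c>0$ with the following property. For $J\ge-1$, $\lambda\ge1$ and $N\ge2$, the set of $Q\in\Sym_g(\R)/\Sym_g(\Z)$ such that
\[
\max_{T\in\Z\cap[N,2N]}\ \sup_\ell|S_{1_\Omega-\chi_J}(Q,\ell;T)|>\lambda N^{g/2}
\]
has measure $O(2^{-J/4}\lambda^{-q})+O_J(N^{-c})$.
\end{proposition}

\begin{proof}
We may assume that $N$ is large in terms of $J$. Choose small constants $c_1,c_2>0$, and then a much smaller $\eta>0$. Take integers $J_1,J_2$ with $2^{J_1}\asymp N^{c_1}$ and $2^{J_2}\asymp N^{1-c_2}$, and write
\[
1_\Omega-\chi_J=\sum_{J<j\le J_1}F_j+\sum_{J_1<j\le J_2}F_j+(1_\Omega-\chi_{J_2}).
\]
By \eqref{eq:slice}, $|S_{F_j}(Q,\ell;T)|\ll N^{g/2}\cM_{F_j}(\su_Q\sa_N)$. We estimate the three parts in turn, with $\Phi(x)=(x-N^{-\eta})_+^q$.

\emph{Thick layers.} Let $\cM=\sum_{J<j\le J_1}\cM_{F_j}$, $H=N^{c_1}$ and $\rho=N^{-Cc_1}$, where $C$ is large and independent of $c_1$. By Lemma~\ref{lem:height}(2), the $\rho$-neighborhood of $\{\cM>c\lambda\}\cup\{\Hgt>H\}$ lies in $\{\cM>c\lambda/2\}\cup\{\Hgt>H/2\}$. By \eqref{eq:transfer} and \eqref{eq:sumlayers},
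\[
\mu_N(\cM>c\lambda)\ll2^{-J/4}\lambda^{-q}+H^{-q/4}+\rho^{-l_0}N^{-c_0}.
\]
This is acceptable if $c_1$ is small.

\emph{Thin layers.} Let $J_1<j\le J_2$ and $\delta=2^{-j}$. Then $\delta\ll N^{-c_1}$ and $Y\asymp\delta N\gg N^{c_2}$. A hyperplane contains $O(N^{g-1})$ integer points of a cube of side $O(N)$, so Proposition~\ref{prop:mean}(b) applies with $\tau\ll1/Y$. Combining it with \eqref{eq:sup2} and \eqref{eq:slice}, we find
\[
\mu_N\big(\cM_{F_j}>CN^{-\eta},\ \Hgt\le N^\eta\big)\ll N^{(q+1)\eta}\big(N^{-cc_2}+N^{-c_1+2\eta}\big)\ll N^{-\eta}.
\]
Here the factor $\delta^{-g-1}$ of \eqref{eq:sup2} has cancelled against $\delta^{g+1}$. By \eqref{eq:transfer} we also have $\mu_N(\Hgt>N^\eta)\ll N^{-\eta}$. There are $O(\log N)$ such layers. Outside a set of measure $O(N^{-\eta}\log N)$, they therefore contribute $o(N^{g/2})$ in total.

\emph{The sharp edge.} Fix an integer $T\in[N,2N]$. The function $a(n)=(1_\Omega-\chi_{J_2})(n/T)$ is supported in a set $A$ of thickness $Y\asymp N^{c_2}$. Put $\tau=N^{-1/(4q)}$. As long as some hyperplane contains more than $\tau YN^{g-1}$ of the remaining points of $A$, remove those points. Since $|A|\ll YN^{g-1}$, this process stops after $O(1/\tau)$ steps.

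By Proposition~\ref{prop:mean}(c), the normalized sum over each removed piece is at most $\tau N^{-\eta}$ for all $\ell$, except for a set of $Q$ of measure $O(N^{-2+q\eta+\eps}\tau^{-q})$. Taking the union over the pieces and over $T$ gives measure $O(N^{-1/4})$.

To the rest of $A$ we apply \eqref{eq:nikolskii} with $k=g$, and Proposition~\ref{prop:mean}(b). The normalized sum is $O(N^{-\eta})$ for all $\ell$ and all $T$, except for a set of $Q$ of measure
\[
\ll N\cdot N^{g+q\eta+\eps}(Y/N)^{g+1}\big(\tau^c+N^{2\eta}Y/N\big)\ll N^{(g+1)c_2+q\eta+\eps}\big(\tau^c+N^{-1/2}\big).
\]
This is $O(N^{-\eta})$ if $c_2$ and $\eta$ are small. So the sharp edge also contributes $o(N^{g/2})$ outside an acceptable set.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:B}(1)}
Apply Proposition~\ref{prop:slice} with $J=-1$, $N=2^n$ and $\lambda=\eps\psi(n\log2)$. The measures of the exceptional sets are summable. The Borel--Cantelli lemma, followed by $\eps\to0$, gives the result. \qed

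\paragraph{Proof of Theorem \ref{thm:B}(2)}
Take $\lambda_n$ as in \eqref{eq:lambda}, and write $N=2^n$. Let $E_n$ be the set of $Q$ with $\Hgt_\theta(\su_Q\sa_N)\ge\lambda_n^4$. Let $E_n(\eps)\subset E_n$ be the subset on which $|S_\Omega(Q,0;N)|\le\eps\lambda_nN^{g/2}$. We claim that
\begin{equation}\label{eq:claim}
\limsup_{M\to\infty}\frac{\sum_{n\le M}|E_n(\eps)|}{\sum_{n\le M}\lambda_n^{-q}}\longrightarrow0\qquad\text{as }\eps\to0 .
\end{equation}

Granting this, let $\mathcal Z$ be the set of $Q$ with $S_\Omega(Q,0;N)=o(\lambda_nN^{g/2})$. A point of $\mathcal Z$ lies in $E_n\setminus E_n(\eps)$ for only finitely many $n$. By Fatou's lemma and \eqref{eq:claim},
\[
\int_{\mathcal Z}\liminf_{M\to\infty}\frac{\#\{n\le M:Q\in E_n\}}{\sum_{n\le M}\lambda_n^{-q}}\,dQ=0 .
\]
The integrand is positive almost everywhere, by Proposition~\ref{prop:KM} and the remark following it. So $\mathcal Z$ is null, and the theorem follows from \eqref{eq:lambda}.

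To prove \eqref{eq:claim}, fix $\eps$ and $J$, and write $\lambda=\lambda_n$, which tends to infinity. By Proposition~\ref{prop:slice} we have $\Theta_{\chi_J}(\su_Q\sa_N,0)\le2\eps\lambda$ on $E_n(\eps)$, outside a set of measure $O(2^{-J/4}(\eps\lambda)^{-q})+O_J(N^{-c})$. We pass from $\mu_N$ to $\mu$ by \eqref{eq:transfer}, as we did for the thick layers. Up to a further error $O(N^{-c})$, it remains to bound the $\mu$-measure of
\[
\mathcal A=\{\Hgt_\theta\ge\lambda^4/2,\ \ \Theta_{\chi_J}(\cdot,0)\le3\eps\lambda\}.
\]

A point of $\mathcal A$ is represented by $\su_S\sm_B\kappa$ with $(\det B)^2\ge\lambda^4/2$, where $S$ is taken modulo $\Sym_g(\Z)$ and $B$ modulo $\GL_g(\Z)$. In these coordinates Haar measure is $|\det B|^{-(g+1)}dS\,dB\,d\kappa$, where $dB$ is Haar measure on $\GL_g(\R)$. The space of unimodular lattices has finite volume. So, for each fixed $V$, the part on which $B\Z^g$ has a non-zero vector shorter than $V$ has measure $o(\lambda^{-q})$. On the other part,
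\[
\Theta_{\chi_J}(\su_S\sm_B\kappa,0)\ge|\det B|^{1/2}\big(|R(\kappa)\chi_J(0)|-O_J(1/V)\big).
\]
For large $V$ this forces $|R(\kappa)\chi_J(0)|\le5\eps$. Hence the upper limit in \eqref{eq:claim} is
\[
\ll2^{-J/4}\eps^{-q}+\big|\{\kappa\in K:|R(\kappa)\chi_J(0)|\le5\eps\}\big| .
\]

Let $J\to\infty$. By \eqref{eq:kernel}, for almost every $\kappa$ the number $|R(\kappa)\chi_J(0)|$ converges to
\[
\det(I+S^2)^{1/4}\Big|\int_\Omega e(\tfrac12S[w])\,dw\Big|,
\]
where $S$ is now the symmetric matrix attached to $\kappa$. The integral is real analytic in $S$ and is non-zero at $S=0$, so it vanishes only on a null set. Letting $\eps\to0$ proves \eqref{eq:claim}. \qed

\end{document}
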